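# Phase ordering for the Ising model on $\mathbb Z^d$ in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge2$ there is a $p_0<1$, independent of the temperature, such that Ising Glauber dynamics on $\mathbb Z^d$ started from i.i.d. spins with plus density $p\ge p_0$ converges to the plus state. This was known at zero temperature and in dimension two. At low temperature we show that the convergence is faster than any power of time. For $d\ge3$ this rate is new even from the all-plus configuration. The proof adapts the multiscale argument by which erosion of finite droplets implies fixation. The erosion estimate comes from a new isoperimetric inequality for the plus phase.

## 1. Introduction

Fix $d\ge2$ and $\beta\in[0,\infty]$. Each site of $\mathbb Z^d$ has a rate-one Poisson clock, and each ring has an independent uniform mark $U\in[0,1]$. When the clock at $x$ rings, the spin at $x$ becomes $+$ if $U\le\psi(h)$ and $-$ otherwise. Here $h$ is the sum of the neighbouring spins and $\psi(h)=(1+e^{-2\beta h})^{-1}$. For $\beta=\infty$ we take the limiting values $0,\frac12,1$.

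All processes use the same clocks and marks. Let $X^A$ be the process started with minus spins exactly on $A$, and put $X^+=X^\emptyset$. The law of $X_t^+$ decreases to the plus state $\mu^+$, which is stationary [Lig]. Let $X=X^\xi$, where $\xi$ contains each site independently with probability $1-p$.

The *phase ordering problem* asks whether there is a $p<1$ such that the law of $X_t$ converges to $\mu^+$ at all temperatures. A version was posed by Liggett [Lig, Ch. IV, Open Problem 7]; see [GSl]. The difficulty is that $p$ is chosen before $\beta$, so the initial state can contain far more minus spins than $\mu^+$ does.

### Previous results

* **Zero temperature.** Fontes, Schonmann and Sidoravicius [FSS] solved the case $\beta=\infty$ for all $d\ge2$. Morris [Mo] showed that the threshold density tends to $1/2$ as $d\to\infty$. Blanquicett [Bl] extended the method of [FSS] to the two-dimensional critical $\mathcal U$-Ising and $\mathcal U$-voter dynamics that erode droplets in polynomial time.
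* **Dimension two.** Gheissari and Sly [GSl] solved the problem on $\mathbb Z^2$ for all $\beta>\beta_c$, with rate $\exp(-c(\log t)^{10})$.
* **Dimensions $d\ge3$.** Here the result of [GSl] is conditional on a quasi-polynomial bound, uniform in $\beta$, for the mixing time in a box of side $L$ with plus boundary. Polynomial mixing was recently proved for $d=2$ [GG]. For $d\ge3$ the best bound I know is $\exp(O(L^{d-2}\log^2L))$ [Su].
* **All-plus start.** For $d\ge3$ and $\beta>\beta_c$, Gheissari and Sinclair [GSi] proved that $X_t^+$ converges at rate $\exp(-c(\log t)^{1/(d-1)})$. Inserting [Su] into their argument still gives a rate slower than every power of $t$. On a torus with $N$ sites they proved that quasi-polynomially many updates suffice to mix within the plus phase. They asked for a polynomial bound, or even $N^{1+o(1)}$.
* **Other graphs.** Phase ordering is known on trees [CM] and on random regular graphs [GSS, PS, LiS].

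### New results

**Theorem 1.** For every $d\ge2$ there are $p_0<1$ and $\beta_0,t_0<\infty$, depending only on $d$, such that the following hold for all $p\in[p_0,1]$.

(a) For every $\beta\in[0,\infty]$, the law of $X_t$ converges weakly to $\mu^+$.

(b) For every $\beta\in[\beta_0,\infty]$, every $t\ge t_0$ and every finite $V\subset\mathbb Z^d$,
$$\big\|\mathbb P(X_t|_V\in\cdot)-\mu^+|_V\big\|_{TV}\le |V|\exp\big(-(\log t)^{1+1/d^2}\big).$$

(c) For every $\beta\in[\beta_0,\infty]$, almost surely each site $x$ satisfies $X_t(x)=X_t^+(x)$ for all large $t$.

Part (c) is the positive-temperature form of fixation. For the next statement, let $\hat\pi_n$ be the Gibbs measure on $(\mathbb Z/n\mathbb Z)^d$ conditioned on nonnegative magnetization.

**Corollary 2.** Fix $\beta\in[\beta_0,\infty)$, $p\in[p_0,1]$ and $k>0$. There is $c>0$ such that, for large $n$, the dynamics on $(\mathbb Z/n\mathbb Z)^d$ started from i.i.d. spins of density $p$ is within total variation distance $n^{-k}$ of $\hat\pi_n$ whenever
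$$\exp\Big(\big(2(k+d)\log n\big)^{d^2/(d^2+1)}\Big)\le t\le e^{cn^{d-1}}.$$

Thus $N^{1+o(1)}$ updates suffice, where $N=n^d$. The case $p=1$ answers the question of [GSi] at low temperature.

The new case is $d\ge3$; for $d=2$ our rate is weaker than that of [GSl]. We do not prove the mixing hypothesis of [GSl], nor the conjecture that every $p>1/2$ works. For $\beta_c<\beta<\beta_0$ we obtain only the rate of convergence of $X^+$.

### Method

The key idea of [FSS] and [Bl] is that a multiscale induction turns an erosion estimate for finite droplets into fixation. In [Bl], droplets are confined by bootstrap percolation and eroded by a one-dimensional martingale argument. We follow this plan with two changes.

First, we measure a droplet by the number of initial minus spins that cause it, and not by its diameter. We prove that any $(\log t)^{1+\alpha}$ initial minus spins are forgotten by time $t$ with high probability, for some $\alpha>0$ (Section 5). The induction in Section 6 needs nothing more.

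Second, the bootstrap argument works only at scales where thermal noise is rare. At larger scales we use an isoperimetric inequality (Section 3). Its main step removes a large droplet by intersecting it with an independent droplet that slides away. The four functions theorem shows that this costs little free energy.

Some tools are borrowed. Encoding a path by a complementary configuration goes back to [JS]. Galanis and Štefankovič [GaS], building on [HMRW], combined disagreement paths, weak Poincaré inequalities, annealing and monotonicity on random graphs. Lemma 7 and Section 4 use the same combination.

## 2. Preliminaries

Constants $C$ depend only on $d$ and may change from line to line. "Large" means larger than a constant depending only on $d$, and never on $\beta$. Distances are in $\ell^\infty$ unless stated otherwise, and $\Lambda_m=[-m,m]^d\cap\mathbb Z^d$.

### 2.1 Dynamics

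The coupling preserves the pointwise order of configurations. Put
$$\varphi(t)=\mathbb P(X_t^+(0)=+)-\mu^+(\sigma_0=+),$$
which decreases to $0$. Let $Y$ be the process with $Y_0\sim\mu^+$ independent of the clocks and marks. Since $Y_t\sim\mu^+$ and $Y_t\le X_t^+$,
$$\mathbb P\big(Y_t(y)\ne X_t^+(y)\big)=\varphi(t).\tag{1}$$

A *$T$-path* from $x$ to $y$ is a self-avoiding lattice path $x=x_0,\dots,x_n=y$, with $n\ge0$, such that $x_1,\dots,x_n$ ring at increasing times in $[0,T]$. Up to time $T$, the spin at $y$ can depend on the initial spin at $x$ only if such a path exists.

For an integer $L$ put $T=L/(15d)$. Call $y$ *$L$-fast* if a $T$-path of length $L$ starts or ends at $y$. This event depends only on the clocks within distance $L$ of $y$, and
$$\mathbb P(y\text{ is }L\text{-fast})\le 2(2dT)^L/L!\le2e^{-L}.\tag{2}$$
If $y$ is not $L$-fast, its spin up to time $T$ is determined by the initial spins, clocks and marks within distance $L$ of $y$.

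### 2.2 Contours

From here to the end of Section 4, $\beta<\infty$. Let $\partial\sigma$ be the set of edges whose endpoints have different spins in $\sigma$, and let $\partial V$ be the edge boundary of a set $V$. For finite $\Lambda$, let $\Omega_\Lambda$ be the set of configurations equal to $+$ outside $\Lambda$. Let $\mu_\Lambda(\sigma)\propto e^{-2\beta|\partial\sigma|}$ on $\Omega_\Lambda$.

Two edges are adjacent if they lie on a common unit square. A *contour* is a nonempty connected set of edges of the form $\gamma=\partial V$ with $V$ finite. We write $V=\operatorname{int}\gamma$.

Suppose $\sigma$ has finitely many minus spins. Each component of $\partial\sigma$ meets every unit square, and hence every cycle, in an even number of edges. It is therefore a contour. Let $\Gamma(\sigma)$ be the set of these components. Then
$$\sigma_x=(-1)^{\#\{\gamma\in\Gamma(\sigma):\,x\in\operatorname{int}\gamma\}}.$$
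For $\gamma\in\Gamma(\sigma)$, a connected set on which $\sigma$ is constant is either contained in $\operatorname{int}\gamma$ or disjoint from it.

Every axis-parallel ray from a site of $\operatorname{int}\gamma$ contains an edge of $\gamma$. This gives three standard facts.

* The set $\operatorname{int}\gamma$ has diameter less than $|\gamma|$, and $|\operatorname{int}\gamma|\le|\gamma|^2/2$.
* If $\sigma\in\Omega_{\Lambda_m}$, the interiors of its contours lie in $\Lambda_m$.
* At most $C_0^n$ contours of size $n$ have a given site in their interior, where $C_0=C_0(d)\ge1$.

Fix $\beta_0$ with $C_0e^{-\beta_0/2}\le1/17$, and assume $\beta\ge\beta_0$ until Section 7. Then
$$\sum_{\gamma:\ x\in\operatorname{int}\gamma,\ |\gamma|>n}e^{-\beta|\gamma|/2}\le 17^{-n}/16\qquad(n=0,1,2,\dots).\tag{3}$$

For every finite set $F$ of edges,
$$\mu_\Lambda(F\subset\partial\sigma)\le e^{-2\beta|F|}.\tag{4}$$
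To see this, note that the mean of $\exp(-2\beta\sum_{xy\in F}\sigma_x\sigma_y)$ is a ratio of partition functions, with the couplings on $F$ reversed in the numerator. In the high-temperature expansion all terms of the denominator are nonnegative, and reversal changes only their signs. The ratio is therefore at most $1$, and Markov's inequality gives (4).

Call a random element $\sigma$ of some $\Omega_\Lambda$ *$M$-Peierls* if $\mathbb P(F\subset\partial\sigma)\le Me^{-\beta|F|}$ for all finite $F$. By (4), a sample of $\mu_\Lambda$ is $1$-Peierls. So is the pointwise product $\sigma\sigma'$ of independent samples of $\mu_\Lambda$ and $\mu_{\Lambda'}$, because $\partial(\sigma\sigma')\subset\partial\sigma\cup\partial\sigma'$ and $2e^{-2\beta}\le e^{-\beta}$.

If $\sigma$ is $M$-Peierls and $0\le a_\gamma\le\beta|\gamma|/2$, then
$$\mathbb E\exp\sum_{\gamma\in\Gamma(\sigma)}a_\gamma\le M\exp\sum_\gamma\min(1,a_\gamma)\,e^{-\beta|\gamma|/2}.\tag{5}$$
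Indeed, expand $\prod_\gamma\big(1+(e^{a_\gamma}-1)\mathbf 1_{\gamma\in\Gamma(\sigma)}\big)$. Then use that distinct contours of $\sigma$ are disjoint, and that $e^a-1\le\min(1,a)e^a$.

### 2.3 Exchanging spins

Let $D=\{x:\sigma_x\ne\sigma'_x\}$. Obtain $(\eta,\eta')$ from $(\sigma,\sigma')$ by exchanging the two configurations on a set $D'\subset D$. Checking each edge gives
$$\big|\,|\partial\eta|+|\partial\eta'|-|\partial\sigma|-|\partial\sigma'|\,\big|\le2\,e(D',D\setminus D'),\tag{6}$$
where $e(\cdot,\cdot)$ counts the edges between two sets. We control the right side with a standard separator argument.

**Lemma 3.** Let $D\subset\mathbb Z^d$ be finite, with connected components of size at most $v$. Then $D$ can be ordered so that $e(D',D\setminus D')\le Cv^{1-1/d}$ for every initial segment $D'$.

*Proof.* We list the components one after another, so it suffices to order an arbitrary set of $v\ge2$ sites.

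Let $a_i$ be minimal such that at least $v/(4d)$ of the sites have $x_i\le a_i$. Let $b_i$ be maximal such that at least $v/(4d)$ have $x_i\ge b_i$. The box $\prod_i[a_i,b_i]$ contains more than $v/2$ sites, so $b_i-a_i\ge\frac12(v/2)^{1/d}$ for some $i$.

The set spans at most $v$ edges in direction $i$. Hence some hyperplane $x_i=h+\frac12$ with $a_i\le h<b_i$ cuts at most $4v^{1-1/d}$ of them. Each side contains at most $(1-\frac1{4d})v$ sites. Put one side before the other and recurse. An initial segment cuts edges of at most one split at each depth, and the resulting bounds form a geometric series. ∎

## 3. An isoperimetric inequality

For $S\subset\Omega_\Lambda$, let $\operatorname{bd}S$ be the set of $\sigma\in\Omega_\Lambda$ whose membership of $S$ can be changed by flipping one spin in $\Lambda$. Thus $\operatorname{bd}S=\operatorname{bd}(S^c)$.

**Theorem 4.** Let $m$ be large, $\Lambda\subset\Lambda_m$ and $\mu=\mu_\Lambda$. If $e^{-\beta m/200}\le\mu(S)\le\frac12$, then
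$$\mu(\operatorname{bd}S)\ge\exp\big(-C\beta m^{1-1/d^2}\log m\big)\,\mu(S).$$

### 3.1 Coarse shapes

Put $\ell=\lceil m^{1/d^2}\rceil$ and $\Lambda^*=\Lambda_{2m^4}$. A *block* is a set $\ell z+\{0,\dots,\ell-1\}^d$ with $z\in\mathbb Z^d$. A contour is *short* if it has at most $\ell$ edges, and *long* otherwise. A block is *crowded* for $\sigma$ if more than $1/8$ of its sites lie inside short contours of $\sigma$.

Call $\sigma\in\Omega_{\Lambda^*}$ *$u$-regular* if its long contours have at most $u$ edges in total and it has at most $u/\ell$ crowded blocks.

**Lemma 5.** If $\sigma\in\Omega_{\Lambda^*}$ is $M$-Peierls and $u\ge m$, then $\sigma$ fails to be $u$-regular with probability at most $Me^{-\beta u/100}$.

*Proof.* Apply (5) with $a_\gamma=\beta|\gamma|/2$ for long contours with interior in $\Lambda^*$, and $a_\gamma=0$ otherwise. By (3), the sum on the right is at most $|\Lambda^*|17^{-\ell}\le1$. So the first condition fails with probability at most $Me^{1-\beta u/2}$.

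Now let $R$ be a union of $k=\lfloor u/\ell\rfloor+1$ blocks. For short $\gamma$ put
$$a_\gamma=\frac{\beta}{2\ell}\,|R\cap\operatorname{int}\gamma|\le\beta|\gamma|/2,$$
and put $a_\gamma=0$ otherwise. By (3), the right side of (5) is at most $M\exp(\beta|R|/(32\ell))$. If all $k$ blocks are crowded, then $\sum_{\gamma\in\Gamma(\sigma)}a_\gamma\ge\beta|R|/(16\ell)$. Since $|R|\ge k\ell^2$, this has probability at most $Me^{-\beta k\ell/32}$.

Crowded blocks meet $\Lambda^*$, so there are at most $|\Lambda^*|^k\le e^{\beta k\ell/64}$ choices of $R$. The second condition therefore fails with probability at most $Me^{-\beta u/64}$. Add the two bounds. ∎

From now on *regular* means $700m$-regular. A *shape* is a finite set $B$ of blocks. Its *faces* are the pairs of neighbouring blocks with exactly one member in $B$. Let $\chi_B$ be the configuration that is minus exactly on the blocks of $B$.

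Let $\bar\sigma$ be $\sigma$ with its short contours erased, so that $\partial\bar\sigma$ is the union of the long contours. Let $B(\sigma)$ be the set of blocks on which $\bar\sigma\equiv-$. A block is *bad* for $\sigma$ if it is crowded or contains an endpoint of an edge of $\partial\bar\sigma$, and *good* otherwise. On a good block, $\bar\sigma$ is constant and agrees with $\sigma$ on at least $7/8$ of the sites.

A long contour $\gamma$ can be traversed in $2|\gamma|$ steps between adjacent edges, so it touches at most $C|\gamma|/\ell$ blocks. Also, the outer block of each face of $B(\sigma)$ is bad. We may therefore fix an integer $r\le Cm/\ell$ such that

> every regular $\sigma$ has at most $r$ bad blocks, and $B(\sigma)$ has at most $r$ faces.

A shape is determined by its faces. So the number $H$ of shapes of regular configurations satisfies
$$\log H\le C(m/\ell)\log m.\tag{7}$$

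Let $\Delta_\theta(\sigma,B)$ be the number of blocks in which $\sigma$ differs from $\chi_B$ on more than a fraction $\theta$ of the sites. Write $\vee$ and $\wedge$ for pointwise maximum and minimum. We use four facts.

* **(F1)** If $\sigma$ is regular, then $\Delta_{1/8}(\sigma,B(\sigma))\le r$, and $\Delta_{1/8}(\sigma,B)\le\Delta_{1/4}(\sigma,B)+r$ for every $B$.
* **(F2)** If $\eta_x\in\{\sigma_x,\sigma'_x\}$ for all $x$, then $\Delta_{1/4}(\eta,B)\le\Delta_{1/8}(\sigma,B)+\Delta_{1/8}(\sigma',B)$.
* **(F3)** $\Delta_{1/4}(\sigma\vee\tau,B\cap K)\le\Delta_{1/8}(\sigma,B)+\Delta_{1/8}(\tau,K)$.
* **(F4)** $\Delta_{1/4}(\sigma,B')\le\Delta_{1/4}(\sigma,B)+|B\triangle B'|$.

Fact (F1) holds because, on a good block, $\sigma$ differs from any constant on at most $1/8$ or at least $7/8$ of the sites. The others are immediate, using $\chi_{B\cap K}=\chi_B\vee\chi_K$ for (F3). Finally, put
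$$\mathcal N_j(B)=\{\sigma\in\Omega_\Lambda:\Delta_{1/4}(\sigma,B)\le jr\}.$$

### 3.2 Sliding a droplet away

We use the four functions theorem of Ahlswede and Daykin [AD] in the following form. Let $\mu,\nu$ be probability measures on $\{\pm\}^V$, with $V$ finite, such that
$$\mu(\sigma)\nu(\tau)\le\mu(\sigma\vee\tau)\,\nu(\sigma\wedge\tau)\quad\text{for all }\sigma,\tau.$$
Then for all sets $\mathcal A,\mathcal V$ of configurations,
$$\mu(\mathcal A)\nu(\mathcal V)\le\mu(\mathcal A\vee\mathcal V)\,\nu(\mathcal A\wedge\mathcal V)\le\mu(\mathcal A\vee\mathcal V).\tag{8}$$
Here $\mathcal A\vee\mathcal V=\{\sigma\vee\tau:\sigma\in\mathcal A,\tau\in\mathcal V\}$, and similarly for $\wedge$.

**Lemma 6.** Let $\mathcal A\subset\Omega_\Lambda$ be a nonempty set of $m$-regular configurations, all with the same shape $B$. There are shapes $B=B_0,B_1,\dots,B_J=\emptyset$ such that $|B_i\triangle B_{i+1}|\le r$ for $i<J$ and
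$$\mu(\mathcal N_2(B_i))\ge\mu(\mathcal A)/(2H)\qquad\text{for }i\le J.$$

*Proof.* *Step 1: a second droplet covering $B$.* Pick $\sigma\in\mathcal A$ and let $A$ be the minus set of $\bar\sigma$. Then $|\partial A|\le m$, and $A$ contains every block of $B$. Let $\nu=\mu_{\Lambda^*}(\,\cdot\mid\tau\equiv-\text{ on }A)$.

Flipping all spins of $A$ is a bijection $\tau\mapsto\tau^\circ$ from the support of $\nu$ to $\Omega_{\Lambda^*\setminus A}$, and $\partial\tau\triangle\partial\tau^\circ=\partial A$. Hence $\nu(\tau)\le e^{4\beta m}\mu_{\Lambda^*\setminus A}(\tau^\circ)$. By (4),
$$\nu(F\subset\partial\tau)\le e^{4\beta m}e^{-2\beta(|F|-m)}.$$
So $\nu$ is $e^{6\beta m}$-Peierls. By Lemma 5, $\tau$ is regular with probability at least $\frac12$. There is therefore a shape $K$ such that
$$\mathcal V=\{\tau\in\operatorname{supp}\nu:\ \tau\text{ is regular and }B(\tau)=K\}$$
satisfies $\nu(\mathcal V)\ge1/(2H)$.

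Each $\tau\in\mathcal V$ is identically minus on each block of $B$. A block has too many sites to lie inside a short contour, so $\bar\tau\equiv-$ on these blocks. Thus $B\subset K$.

*Step 2: sliding.* Let $\nu_i,\mathcal V_i,K_i$ be the translates of $\nu,\mathcal V,K$ by $i\ell e_1$, and put $B_i=B\cap K_i$. Then $B_0=B$. Since $K$ has at most $r$ faces, $|B_i\triangle B_{i+1}|\le r$.

The blocks of $K$ are covered by interiors of long contours, so $|K|\ell^d\le(700m)^2$. For large $m$ this gives $|K|\le m^2/\ell$. At most $|K|^2$ values of $i$ have $B_i\ne\emptyset$. So $B_J=\emptyset$ for some $J$ with $J\ell\le m^4$. In particular $\Lambda\subset\Lambda^*+i\ell e_1$ for all $0\le i\le J$.

Fix such an $i$. If $\sigma\in\Omega_\Lambda$ and $\tau\in\operatorname{supp}\nu_i$, then $\sigma\vee\tau\in\Omega_\Lambda$ and $\sigma\wedge\tau\in\operatorname{supp}\nu_i$. Moreover,
$$|\partial(\sigma\vee\tau)|+|\partial(\sigma\wedge\tau)|\le|\partial\sigma|+|\partial\tau|.$$
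Hence (8) applies to $\mu$ and $\nu_i$, and gives $\mu(\mathcal A\vee\mathcal V_i)\ge\mu(\mathcal A)/(2H)$. By (F1) and (F3), $\mathcal A\vee\mathcal V_i\subset\mathcal N_2(B_i)$. ∎

### 3.3 Expansion near one shape

**Lemma 7.** Let $B$ be a shape, $S\subset\Omega_\Lambda$ and $w\ge e^{-\beta m}$. Suppose that $\mathcal N_3(B)\cap S$ and $\mathcal N_3(B)\setminus S$ both have measure at least $w$. Then $\mu(\operatorname{bd}S)\ge w\,e^{-C\beta m/\ell}$.

*Proof.* Write $\mathcal N_j=\mathcal N_j(B)$. Since $\mu(\mathcal N_3)\ge e^{-\beta m}$, some $j\in\{3,8,\dots,5\ell-2\}$ satisfies
$$\mu(\mathcal N_{j+5})\le e^{\beta m/\ell}\mu(\mathcal N_j).\tag{9}$$
Replacing $S$ by its complement if necessary, assume $\mu(\mathcal N_j\setminus S)\ge\mu(\mathcal N_j)/2$.

Let $G$ be the set of pairs $(\sigma,\sigma')\in(\mathcal N_3\cap S)\times(\mathcal N_j\setminus S)$ for which $\sigma$, $\sigma'$ and $\sigma\sigma'$ are all regular. By Lemma 5,
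$$(\mu\otimes\mu)(G)\ge\tfrac12w\,\mu(\mathcal N_j)-3e^{-7\beta m}\ge\tfrac14w\,\mu(\mathcal N_j).\tag{10}$$

*Disagreement components are small.* Fix $(\sigma,\sigma')\in G$. Put $\rho=\sigma\sigma'$ and $D=\{x:\rho_x=-\}$. A component of $D$ that lies inside a short contour of $\rho$ has at most $\ell^2$ sites.

On any other component, $\bar\rho=-$. Every block that meets such a component is either bad for $\rho$, or has $\sigma\ne\sigma'$ on at least $7/8$ of its sites. In the second case it is counted by $\Delta_{1/4}(\sigma,B)$ or by $\Delta_{1/4}(\sigma',B)$. So every component of $D$ has at most $(j+4)r\ell^d\le Cm\ell^d$ sites.

By Lemma 3 there is an ordering of $D$, depending only on $D$, whose initial segments $D_i$ satisfy
$$e(D_i,D\setminus D_i)\le C(m\ell^d)^{1-1/d}\le Cm/\ell.$$
The last step uses $\ell^d\le2^dm^{1/d}$.

*Encoding.* Obtain $(\eta_i,\eta_i')$ by exchanging $\sigma$ and $\sigma'$ on $D_i$. The sequence $\eta_i$ leads from $\sigma\in S$ to $\sigma'\notin S$ by single flips. So $\eta_i\in\operatorname{bd}S$ for some $0\le i<|\Lambda|$; take the first such $i$. By (F1) and (F2), $\eta'_i\in\mathcal N_{j+5}$. By (6),
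$$\mu(\sigma)\mu(\sigma')\le e^{C\beta m/\ell}\mu(\eta_i)\mu(\eta_i').$$
The triple $(\eta_i,\eta_i',i)$ determines $(\sigma,\sigma')$, because $D$ is also the disagreement set of $\eta_i$ and $\eta_i'$. Summing over $G$,
$$(\mu\otimes\mu)(G)\le|\Lambda|\,e^{C\beta m/\ell}\,\mu(\operatorname{bd}S)\,\mu(\mathcal N_{j+5}).$$
Combine this with (9) and (10). ∎

### 3.4 Proof of Theorem 4

By Lemma 5, the configurations that are not $m$-regular have measure at most $e^{-\beta m/100}\le\mu(S)/2$. So there are sets $\mathcal A\subset S$ and $\mathcal A'\subset S^c$ of $m$-regular configurations, with constant shapes $B$ and $B'$, each of measure at least $\mu(S)/(2H)$.

Put $w=\mu(S)/(8H^2)$. By (7), $w\ge e^{-\beta m}$. Apply Lemma 6 to $\mathcal A$ and to $\mathcal A'$, and join the two sequences at the empty shape. This gives shapes $B=B_0,\dots,B_n=B'$, with $n\ge1$, such that
$$|B_i\triangle B_{i+1}|\le r,\qquad\mu(\mathcal N_2(B_i))\ge2w.$$

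By (F1), $\mathcal A\subset\mathcal N_2(B_0)\cap S$ and $\mathcal A'\subset\mathcal N_2(B_n)\setminus S$. Take the largest $i<n$ with $\mu(\mathcal N_2(B_i)\cap S)\ge w$. Then $\mu(\mathcal N_2(B_{i+1})\setminus S)\ge w$. By (F4), both of these sets lie in $\mathcal N_3(B_i)$. Lemma 7 and (7) complete the proof. ∎

## 4. Relaxation from the all-plus configuration

**Proposition 8.** If $m$ is large and $t\ge\exp(C\beta m^{1-1/d^2}\log m)$, then $\varphi(t)\le e^{-\beta m/500}$.

*Proof.* Put $N=|\Lambda_m|$ and $\varepsilon=e^{-\beta m/200}$.

*Step 1: starts of bounded density.* This is Cheeger's argument with an exceptional set; compare [LoS]. Let $\Lambda\subset\Lambda_m$ and $\mu=\mu_\Lambda$. Let $P_s$ be the semigroup of the dynamics on $\Omega_\Lambda$, which is reversible for $\mu$. Let $Q(\sigma,\sigma')$ be $\mu(\sigma)$ times the jump rate from $\sigma$ to $\sigma'$, and put
$$\mathcal E(f)=\tfrac12\sum_{\sigma,\sigma'}Q(\sigma,\sigma')(f(\sigma)-f(\sigma'))^2.$$
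Every flip rate lies in $[e^{-5d\beta},1]$. So Theorem 4 gives
$$Q(S,S^c)\ge\kappa(\mu(S)-\varepsilon)\quad\text{whenever }\mu(S)\le\tfrac12,$$
where $\kappa=\exp(-C\beta m^{1-1/d^2}\log m)$.

Let $0\le f\le2$ have median $a$, and let $h$ be $(f-a)_+$ or $(a-f)_+$. Integrating over the level sets of $h^2$ and then applying Cauchy–Schwarz,
$$\kappa\big(\mu(h^2)-4\varepsilon\big)\le\tfrac12\sum_{\sigma,\sigma'}Q(\sigma,\sigma')\,|h(\sigma)^2-h(\sigma')^2|\le\sqrt{2N\mathcal E(h)\mu(h^2)}.$$
Hence $\mu(h^2)\le8\varepsilon+2N\kappa^{-2}\mathcal E(h)$. Adding the two choices of $h$ gives
$$\operatorname{Var}_\mu f\le16\varepsilon+2N\kappa^{-2}\mathcal E(f).$$
Apply this to $P_sf$, and use $\frac{d}{ds}\operatorname{Var}_\mu P_sf=-2\mathcal E(P_sf)$. We obtain
$$\operatorname{Var}_\mu P_sf\le16\varepsilon+e^{-\kappa^2s/N}.$$
Take $s=N\kappa^{-2}\beta m$. Then every initial law with density at most $2$ is within total variation distance $\sqrt{17\varepsilon}$ of $\mu$ at time $s$.

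*Step 2: releasing one site at a time.* Enumerate $\Lambda_m$ as $x_1,\dots,x_N$ and put $V_i=\{x_1,\dots,x_i\}$. Let $Z$ start from all plus and, during $((i-1)s,is]$, use only the rings in $V_i$. By monotonicity, $X^+\le Z$.

We have $\mu_{V_{i-1}}=\mu_{V_i}(\cdot\mid\sigma_{x_i}=+)$. By (3) and (4), this has density at most $2$ with respect to $\mu_{V_i}$. Step 1 and induction on $i$ show that the law of $Z_{Ns}$ is within $N\sqrt{17\varepsilon}$ of $\mu_{\Lambda_m}$.

*Step 3: removing the boundary.* We use the disagreement argument of [vdB]. Let $\sigma\sim\mu_{\Lambda_m}$ and $\sigma'\sim\mu_{\Lambda_n}$ be independent, with $n>m$. Let $D$ be the component of $0$ in their disagreement set, possibly empty.

On the event $D\subset\Lambda_m$, exchanging the configurations on $D$ is an involution that swaps $\sigma_0$ and $\sigma_0'$. It preserves the measure, by (6). Off this event, $\sigma\sigma'$ has a contour of size greater than $m$ around $0$. By (3), that has probability at most $e^{-\beta m/2}$. Letting $n\to\infty$,
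$$|\mu_{\Lambda_m}(\sigma_0=+)-\mu^+(\sigma_0=+)|\le e^{-\beta m/2}.\tag{11}$$

Therefore $\varphi(Ns)\le N\sqrt{17\varepsilon}+e^{-\beta m/2}\le e^{-\beta m/500}$. Finally, $Ns\le\exp(C\beta m^{1-1/d^2}\log m)$ and $\varphi$ is nonincreasing. ∎

## 5. Erosion, uniformly in the temperature

We prove two erosion estimates. The first is useful when $\beta$ is small compared with the scale.

**Lemma 9.** For $\beta_0\le\beta<\infty$, every finite $A$, and all $y$ and $t$,
$$\mathbb P\big(X_t^A(y)\ne X_t^+(y)\big)\le e^{5d\beta|A|}\varphi(t).$$

*Proof.* The event $\{Y_0\equiv-\text{ on }A\}$ is independent of the clocks and marks. Its probability is at least $(1+e^{4d\beta})^{-|A|}\ge e^{-5d\beta|A|}$. On this event $Y_t\le X_t^A\le X_t^+$. Now use (1). ∎

The second is the covering and martingale argument of [Bl], adapted to dimension $d$ and to rare thermal noise.

**Lemma 10.** There is $C_1=C_1(d)$ such that the following holds for large $n$. If $C_1\log n\le\beta\le\infty$ and $|A|\le n$, then with probability at least $1-e^{-n}$ we have $X_t^A=X_t^+$ for all $t\ge n^{2d+3}$.

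*Proof.* Put $s=n^{2d+3}$ and $L=15ds$. Let $W$ be the set of sites within distance $2L$ of $A$, so that $|W|\le n^C$. Let $\tilde X^A$ and $\tilde X^+$ be the processes that ignore rings outside $W$.

Suppose that no site of $W$ is $L$-fast and that $\tilde X^A$ is all plus at some time in $[0,s]$. Then $\tilde X^A_s=\tilde X^+_s$, by monotonicity. Hence $X_s^A=X_s^+$ at all sites within distance $L$ of $A$. At all other sites they agree because no $s$-path arrives from $A$. It remains to show that $\tilde X^A$ is likely to reach all plus.

*Thermal rings.* Call a ring *thermal* if its mark exceeds $\psi(2)$. Thermal rings occur at rate at most $e^{-4\beta}$ per site, independently of the other rings. A non-thermal ring produces $+$ whenever $h\ge2$, and also when $h=0$ and $U\le\frac12$.

If $C_1$ is large enough, the probability of more than $n$ thermal rings in $W\times[0,s]$ is at most $(e^{-4\beta}|W|s)^n\le e^{-2n}$. Condition on these thermal rings, and assume there are at most $n$.

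*Covering* (compare [AL]). Start with a one-site box at each site of $A$ and at each site with a thermal ring. While two boxes are within graph distance $2$, replace them by the smallest box containing both.

Give each box a weight equal to one plus the number of sites along its longest side. The total weight starts at no more than $4n$ and never increases. So the union $D$ of the final boxes has $|D|\le(4n)^d$. A site outside $D$ has at most one neighbour in $D$ and undergoes no thermal update. Hence $\tilde X^A$ remains plus outside $D$ throughout $[0,s]$.

*Erosion.* Some time interval of length $s/(n+1)$ contains no thermal ring. List $D$ lexicographically as $x_1,\dots,x_{|D|}$. Let $z$ be the largest index such that $x_1,\dots,x_z$ are currently all plus. During this interval, as long as $z<|D|$, the following hold.

* For $i\le z+1$, the $d$ neighbours $x_i-e_1,\dots,x_i-e_d$ are plus, so $h\ge0$ at $x_i$.
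* For $i<z$, the neighbour $x_i+e_d$ is also plus, since it is $x_{i+1}$ or lies outside $D$. So $h\ge2$ and $x_i$ cannot flip.

Thus $z$ increases at rate at least $\frac12$. It decreases only by one, and at rate at most $\frac12$. So $z^2$ has drift at least $\frac12$. By optional stopping, the expected time to reach $z=|D|$ is at most $2|D|^2$ from any state.

Each period of length $6|D|^2$ therefore succeeds with conditional probability at least $2/3$. For large $n$ the interval contains $2n$ such periods. Using (2), the total failure probability is at most $2|W|e^{-L}+2e^{-2n}\le e^{-n}$. ∎

Fix $\alpha=2/(2d^2-1)$. Then $\alpha>1/d^2$ and $(1+\alpha)(1-1/d^2)<1$. Put
$$g(t)=(\log t)^{1+\alpha}.$$

**Proposition 11.** For all large $t$ and all $\beta\in[\beta_0,\infty]$:

(i) $\varphi(t)\le e^{-g(t)}$;

(ii) $\mathbb P\big(X_t^A(y)\ne X_t^+(y)\big)\le e^{-g(t)}$ for every $y$ and every deterministic $A$ with $|A|\le g(t)$.

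*Proof.* Put $n=\lceil g(t)\rceil$, and let $C_2\ge2C_1$ be a sufficiently large constant.

Suppose first that $\beta\le C_2\log n$. Take $m=3000dn$. For large $t$,
$$C\beta m^{1-1/d^2}\log m\le C'n^{1-1/d^2}\log^2n\le\log t.$$
Proposition 8 gives $\varphi(t)\le e^{-6d\beta n}$. This proves (i), and Lemma 9 gives (ii).

Suppose now that $\beta>C_2\log n$. Lemma 10 gives (ii), since $n^{2d+3}\le t$. For (i) we may assume $\beta<\infty$, as otherwise $\varphi=0$. Put $s=n^{4d+6}\le t$ and $L=15ds$. Let $A$ be the set of minus sites of $Y_0$ in $\Lambda_L$.

Apply (5) to $\mu_{\Lambda_R}$, with $a_\gamma=\beta|\gamma|/2$ for contours whose interior meets $\Lambda_L$ and $a_\gamma=0$ otherwise. The sum on the right is at most $C|\Lambda_L|e^{-\beta/2}\le1$. So, except with probability $e^{1-\beta n/2}$, these contours have total size at most $n$ and hence enclose at most $n^2$ sites. Letting $R\to\infty$ gives $\mathbb P(|A|>n^2)\le e^{1-\beta n/2}$.

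The set $A$ is independent of the clocks and marks, and $Y_s(0)=X_s^A(0)$ unless $0$ is $L$-fast. Lemma 10, with $n^2$ in place of $n$, gives
$$\varphi(t)\le\varphi(s)\le2e^{-L}+e^{1-\beta n/2}+e^{-n^2}\le e^{-n}.\qquad∎$$

## 6. The multiscale argument

**Proposition 12.** There is $p_1=p_1(d)<1$ such that, for all $p\ge p_1$, all $\beta\in[\beta_0,\infty]$ and all large $t$,
$$\mathbb P\big(X_t(0)\ne X_t^+(0)\big)\le\tfrac12\exp\big(-(\log t)^{1+1/d^2}\big).$$

At each scale we delete from $\xi$ those initial minus spins that have been forgotten. The remaining set depends on the clocks, so Proposition 11(ii) does not apply to it directly. We show that locally it has few likely values, and take a union bound over them.

*Proof.* **Scales.** Put $b=2\cdot7^d$, and choose an integer $a\ge2$ with $a^{\alpha-1/d^2}\ge b$. Let $L_0=1$ and let $L_1$ be a large integer. For $k\ge1$ put
$$L_{k+1}=L_k^a,\qquad T_k=\frac{L_k}{15d},\qquad g_k=g(T_k),\qquad s_k=b^{1-k}.$$
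Then $s_k\ge(\log L_1/\log L_k)^{\alpha-1/d^2}$ and $g_k\ge\frac12(\log L_k)^{1+\alpha}$. Taking $L_1$ large therefore ensures
$$s_kg_k\ge100d\,(\log L_{k+1})^{1+1/d^2}\qquad\text{for all }k\ge1.\tag{12}$$
A *$k$-cell* is a set $L_kz+\{0,\dots,L_k-1\}^d$, with index $z\in\mathbb Z^d$.

**Deleting forgotten spins.** Put $\xi_1=\xi$. For $k\ge2$, let $\xi_k$ consist of those $x\in\xi_{k-1}$ that lie within distance $L_k$ of a site $y$ such that
$$y\text{ is }L_k\text{-fast}\qquad\text{or}\qquad X_{T_k}^{\xi_{k-1}}(y)\ne X_{T_k}^+(y).$$
We claim that
$$X_t^{\xi_k}=X_t\qquad\text{for all }t\ge T_k.\tag{13}$$
By induction it suffices to show $X_{T_k}^{\xi_k}(y)=X_{T_k}^{\xi_{k-1}}(y)$ for each $y$.

If $X_{T_k}^{\xi_{k-1}}(y)=X_{T_k}^+(y)$, this follows from $X^{\xi_{k-1}}\le X^{\xi_k}\le X^+$. Otherwise, consider any $x\in\xi_{k-1}$ with a $T_k$-path to $y$. Either $x$ is within distance $L_k$ of $y$, or $x$ is itself $L_k$-fast. In both cases $x\in\xi_k$. So the two initial configurations agree at every site that can influence $y$. This proves (13).

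The event $\{x\in\xi_k\}$ is determined by $\xi_{k-1}$ and the marked clocks within distance $2L_k$ of $x$. By induction, it is determined by $\xi$ and the marked clocks within distance $3L_k$. Consequently the sets $\xi_k\cap R$ are independent as $R$ ranges over $k$-cells whose indices are congruent modulo $7$.

**Counting sets.** For finite $A$, let $N_j(A)$ be the number of $j$-cells that meet $A$. Put
$$w_j=\log(4L_{j+1}^d),\qquad I_k(A)=\sum_{j=0}^{k-1}w_jN_j(A).$$
The function $I_k$ is increasing in $A$ and additive over $k$-cells. For $k\ge1$ it satisfies $I_k(A)\ge|A|$. Also,
$$I_{k+1}(A)=\sum_{k\text{-cells }R\text{ meeting }A}\big(w_k+I_k(A\cap R)\big).\tag{14}$$
For every $k$-cell $R$,
$$\sum_{\emptyset\ne A\subset R}e^{-I_k(A)}\le1.\tag{15}$$
This is clear for $k=0$. If it holds for $k$, then by (14) the sum for $k+1$ is at most $(1+e^{-w_k})^{L_{k+1}^d}-1\le e^{1/4}-1$.

**The induction.** For a $k$-cell $R$ put
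$$q_k=\mathbb E\big[e^{s_kI_k(\xi_k\cap R)};\ \xi_k\cap R\ne\emptyset\big].$$
By translation invariance this does not depend on $R$. We prove that
$$q_k\le e^{-s_kg_k/4}\qquad\text{for all }k\ge1.\tag{16}$$
The number $q_1$ does not depend on $\beta$ and tends to $0$ as $p\to1$. Choose $p_1$ so that (16) holds for $k=1$ whenever $p\ge p_1$.

Assume (16) for $k$. Write $L,T,g,s$ for $L_{k+1},T_{k+1},g_{k+1},s_{k+1}$. Let $R$ be a $(k+1)$-cell. Let $R^*$ be the set of sites within distance $2L$ of $R$, which is a union of $5^d$ such cells. Put
$$A=\xi_k\cap R^*,\qquad I=I_{k+1}(A).$$

Split the sum (14) into the $7^d$ congruence classes of $k$-cells. Apply Hölder's inequality across classes and independence within each class. Since $2s=7^{-d}s_k$, and $q_k\le L^{-25d}$ by (12), we get
$$\mathbb Ee^{2sI}\le(1+e^{w_k}q_k)^{(5L)^d}\le2.\tag{17}$$
In particular, $\mathbb P(I>g/2)\le2e^{-sg}$.

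By (15), at most $2^{5^d}e^{g/2}$ deterministic sets $A'\subset R^*$ have $I_{k+1}(A')\le g/2$. Each has $|A'|\le g$, so Proposition 11(ii) applies to it at time $T$.

If $\xi_{k+1}$ meets $R$, then some $y$ within distance $L$ of $R$ is $L$-fast or satisfies $X_T^A(y)\ne X_T^+(y)$. A union bound over $y$ and over the sets $A'$ gives
$$\mathbb P(\xi_{k+1}\cap R\ne\emptyset)\le2e^{-sg}+(3L)^d\big(2e^{-L}+2^{5^d}e^{g/2}e^{-g}\big)\le3e^{-sg}.$$
In the last step, the second term is at most $e^{-g/3}$ because $L_1$ is large, and $s\le1/3$.

Since $\xi_{k+1}\cap R\subset A$, Cauchy–Schwarz, (17) and (12) give
$$q_{k+1}\le\sqrt{2\cdot3e^{-sg}}\le e^{-sg/4}.$$
This proves (16).

**Conclusion.** Let $T_k\le t\le T_{k+1}$, and suppose $X_t(0)\ne X_t^+(0)$. By (13), either $0$ is $L_{k+1}$-fast or $\xi_k$ meets $\Lambda_{L_{k+1}}$. The probability of this is at most
$$2e^{-L_{k+1}}+(3L_{k+1})^dq_k\le\tfrac12\exp\big(-(\log L_{k+1})^{1+1/d^2}\big),$$
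by (12) and (16). Since $t\le L_{k+1}$, the proposition follows. ∎

## 7. Proofs of the main results

*Proof of Theorem 1.* Take $p_0=\max\{p_1,(1+e^{-4d\beta_0})^{-1}\}$.

(b) We have $Y_t\sim\mu^+$. By (1),
$$\mathbb P(X_t(y)\ne Y_t(y))\le\mathbb P(X_t(y)\ne X_t^+(y))+\varphi(t).$$
Apply Propositions 12 and 11(i), and sum over $y\in V$.

(a) For $\beta\ge\beta_0$ this follows from (b). For $\beta<\beta_0$, the $\mu^+$-probability that a spin is plus, given all the others, is at most $p_0$. So we can couple $Y_0\le X_0$. Then $Y_t\le X_t\le X_t^+$, and $\mathbb P(X_t(y)\ne Y_t(y))\le\varphi(t)\to0$.

(c) Let $E_n$ be the event that $X_t(x)\ne X_t^+(x)$ for some $t\in[n,n+1]$. After the first such time, the clock at $x$ stays silent until time $n+1$ with conditional probability at least $e^{-1}$. Hence
$$\mathbb P(E_n)\le e\,\mathbb P\big(X_{n+1}(x)\ne X_{n+1}^+(x)\big).$$
This is summable by Proposition 12, and the Borel–Cantelli lemma applies. ∎

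*Proof of Corollary 2.* In this proof constants may depend on $\beta$. We use two known equilibrium estimates, valid for $\beta>\beta_c$ and large $n$:
$$\big|\hat\pi_n(\sigma_0=+)-\mu_{\Lambda_{\lfloor n/3\rfloor}}(\sigma_0=+)\big|\le e^{-cn},\qquad\hat\pi_n\Big(\sum_x\sigma_x\le1\Big)\le e^{-cn^{d-1}}.$$
The first is weak spatial mixing within a phase [GSi]. The second is the surface-order large deviation bound [Pi, Bo]; see [GSi] for the torus. By (11), the first also holds with $\mu^+$ in place of $\mu_{\Lambda_{\lfloor n/3\rfloor}}$.

Let $X,X^+,Y$ now denote the torus processes, with $Y_0\sim\hat\pi_n$. The chain that rejects flips to negative magnetization is stationary for $\hat\pi_n$, and it agrees with $Y$ until its first rejection. So the law of $Y_t$ is within $n^dt\,e^{-cn^{d-1}}$ of $\hat\pi_n$.

Let $t_n=n^{o(1)}$ be the lower time bound in the statement. By (2), the law of $(X_{t_n}(y),X_{t_n}^+(y))$ is within $e^{-cn}$ of its counterpart on $\mathbb Z^d$. Since $Y\le X^+$, it follows that
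$$\mathbb P\big(Y_{t_n}(y)\ne X^+_{t_n}(y)\big)\le\varphi(t_n)+e^{-cn}.$$
Propositions 11(i) and 12 now give
$$\mathbb P(X_{t_n}\ne Y_{t_n})\le n^d\big(n^{-2(k+d)}+e^{-cn}\big).$$
Once $X$ and $Y$ agree, they agree forever. The corollary follows after decreasing $c$. ∎
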